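# Berry's Random Wave Conjecture for Degenerate Eisenstein Series on $GL(n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we show that the degenerate Eisenstein series on $GL(n)$, viewed at the scale of its wavelength around a random point, converges in law to a Gaussian field. In particular, the Epstein zeta function of a random lattice of fixed dimension satisfies a central limit theorem on the critical line.

## 1. Introduction

### 1.1. Introduction

A typical trajectory of a chaotic classical system fills phase space evenly. Two predictions describe the quantum counterpart. Quantum unique ergodicity (QUE), conjectured by Rudnick and Sarnak [RS], says that the mass of high energy eigenfunctions equidistributes. Berry's random wave conjecture [Be] goes much further: near a random point, an individual eigenfunction should look like a Gaussian superposition of plane waves. Hejhal and Rackner [HR] tested this on the modular surface. Precise formulations are due to Abert, Bergeron and Le Masson [ABL] and to Ingremeau [In].

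On the modular surface, QUE was proved by Luo and Sarnak [LS] for Eisenstein series, and by Lindenstrauss [Li] and Soundararajan [So] for Hecke cusp forms. Berry's conjecture has been approached there through moments. The fourth moment was evaluated by Djanković and Khan [DK] for Eisenstein series, by Humphries and Khan [HK] for dihedral forms, and by Zhu [Zhu] for Hecke–Maass forms. Full Gaussian limits are known on flat tori [Bo] and on random regular graphs [BS].

In higher rank, consider the degenerate Eisenstein series
$$E(g,s)=\frac1{2\zeta(ns)}\sum_{0\ne v\in\mathbb Z^n}|vg|^{-ns},\qquad g\in SL_n(\mathbb R).$$
The sum is the Epstein zeta function of the lattice $\mathbb Z^ng$. Zhang [Zha] proved QUE for $E(g,\frac12+it)$. Its sup-norm was studied by Blomer [Bl], and its quantum variance by Chatzakos, Darreye and Kaneko [CDK]. Södergren [Sö] found limit laws at real points as $n\to\infty$.

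We prove the full random wave conjecture for this series. Throughout, $n\ge3$ is fixed, $d=n-1$ and $\Lambda(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$. Let $V$ be the space of real symmetric $n\times n$ matrices, and $V_0$ its traceless part. Let $\mathbb P$ be the space of lines in $\mathbb R^n$, represented by unit vectors $u$, with uniform probability measure $\sigma$. We embed $\mathbb P$ in $V^*$ by $\xi_u(X)=uXu^T$.

**Theorem 1.1.** *Let $g$ be a random point of $SL_n(\mathbb Z)\backslash SL_n(\mathbb R)$ with any absolutely continuous law. As $t\to\infty$, the random function*
$$Z_t(X)=\Big(\frac{\Lambda(n)}{\log t}\Big)^{1/2}E\Big(g\exp\Big(-\frac X{nt}\Big),\frac12+it\Big),\qquad X\in V_0,$$
*converges in law in $C^\infty(V_0)$ to the centered complex Gaussian field $Z$ with*
$$\mathbb E\,Z(X)\overline{Z(X')}=\int e^{i\xi_u(X-X')}\,d\sigma(u),\qquad \mathbb E\,Z(X)Z(X')=0 .$$

There is no averaging in $t$ and no exceptional set.

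**Corollary 1.2.** *The variable $(\Lambda(n)/\log t)^{1/2}E(g,\frac12+it)$ converges in law to a standard complex Gaussian. For bounded measurable $A$ of positive volume and $0<p\le2$,*
$$\int_A\big|E(g,\tfrac12+it)\big|^p\,dg\sim\Gamma\Big(1+\frac p2\Big)\operatorname{Vol}(A)\Big(\frac{\log t}{\Lambda(n)}\Big)^{p/2}.$$

The case $p=2$ is the QUE theorem of [Zha], in our normalization. We compute no moment beyond the fourth. Gaussianity comes instead from a rigidity theorem.

**Theorem 1.3.** *An ergodic stationary square-integrable random field $V\to\mathbb C$ whose spectral measure is at most a constant multiple of $\sigma$ is Gaussian.*

**Remark 1.4.** The closest precedent is the theorem of Foiaş and Strătilă [FS], extended by Parreau [Pa], in which the spectrum lies on a rationally independent set. The variety $\mathbb P$ satisfies many linear relations, and curvature alone is not enough: the limit laws of theta sums [Ma] give non-Gaussian fields with spectrum on a parabola. Our proof uses that $\mathbb P$ is a *compact* real algebraic set. It gives no rate of convergence, and it does not cover non-degenerate Eisenstein series.

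### 1.2. Strategy for proof of Theorem 1.1

Section 2 reduces Theorem 1.3 to spectra containing no orthogonal lines. In Section 3 the Fourier expansion shows that almost every ergodic component of any limit of $Z_t$ has spectral measure $\sigma$, so that Theorem 1.1 follows from Theorem 1.3.

The rest is a proof by contradiction.

- A field that maximizes a measure of non-Gaussianity is rigid, and its symmetries form a Lie group (Section 4).
- Inside this group we enlarge $V$ to a suitable abelian group $W$ (Section 5).
- Nearby $W$-orbits can separate only by an affine change of time (Section 6). This step is inspired by Ratner's shearing argument [Ra].
- A typical orbit then has many approximate Euclidean symmetries, and the commutator argument from Bieberbach's theorem [Bu] rules these out (Section 7).

## 2. Stationary Fields with Spectrum on $\mathbb P$

### 2.1. Systems and Fourth Moments

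A *system* is a measure-preserving action of $V$ on a standard probability space $(\Omega,m)$. A vector $Y\in L^2(\Omega)$ defines a field $X\mapsto Y(X\omega)$ with spectral measure $\sigma_Y$. We write $Y_A$ for its spectral projection to a set $A$, and $\mathcal A_r$ for averaging over the ball of radius $r$.

Call a compact set $S\subset\mathbb P$ *admissible* if no two of its lines are orthogonal. For $u,w\in S$ we have two facts.

- The sum $\xi_u+\xi_w$ determines $\{u,w\}$, since it has eigenvectors $u\pm w$ with distinct eigenvalues $1\pm u\cdot w$.
- If $u\ne w$, the tangent spaces $T_u=\{u^Ta+a^Tu:a\perp u\}$ and $T_w$ meet only in $0$.

Put $\mathcal H=\mathcal H(\Omega)=\{Y:\sigma_Y\ll\sigma|_S\}$. The matrix $sI$ acts on $\mathcal H$ as $e^{is}$. The following is a stationary form of Zygmund's $L^4$ inequality for the circle.

**Lemma 2.1.** *If $S$ is admissible and $\Omega$ is ergodic, then $\mathcal H\subset L^4$, and for $Y_i\in\mathcal H$*
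$$\mathbb E\,Y_1Y_2\overline{Y_3Y_4}=\langle Y_1,Y_3\rangle\langle Y_2,Y_4\rangle+\langle Y_1,Y_4\rangle\langle Y_2,Y_3\rangle .$$

*Proof.* Let $A,B\subset S$ be disjoint and compact, and put $F=|Y_A|^2$, $G=|Y_B|^2$. By the two facts and compactness, $|\zeta-\zeta'|\gg|\zeta|+|\zeta'|$ for $\zeta\in A-A$ and $\zeta'\in B-B$.

Take a nonzero Schwartz function $\phi\ge0$ with compact Fourier support. The Fourier supports of $F(RX\omega)\phi(X)$ and $G(RX\omega)\phi(X)$ meet inside a ball independent of $R$. By the $L^1$ ergodic theorem, the transforms tend to $(\mathbb EF)\hat\phi$ and $(\mathbb EG)\hat\phi$ uniformly on that ball, in probability. So by Parseval,
$$\int FG(RX\omega)\,\phi^2\,dX\to\mathbb EF\,\mathbb EG\int\phi^2$$
in probability. The ergodic theorem for $FG\ge0$ now gives $\mathbb E\,FG=\mathbb EF\,\mathbb EG$.

Choose finitely many disjoint compact sets of diameter at most $\delta$ that carry all but $\delta$ of $\sigma_Y$. Let $Y_a$ be the projections and $Y'=\sum Y_a$. The products $Y_a\overline{Y_b}$ with $a\ne b$ have disjoint spectra, so their sum has $L^2$ norm at most $\|Y\|^2$. Also $(1-\mathcal A_r)\sum|Y_a|^2$ has $L^1$ norm $O(r\delta)$. Let $\delta\to0$ and then $r\to\infty$ in $(1-\mathcal A_r)|Y'|^2$. Fatou's lemma gives
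$$\big\||Y|^2-\|Y\|^2\big\|_2\le2\|Y\|^2 .$$
Hence $\|Y\|_4\ll\|Y\|_2$ on $\mathcal H$, and
$$\mathbb E|Y'|^4=2\sum_{a\ne b}\|Y_a\|^2\|Y_b\|^2+\sum_a\|Y_a\|_4^4\longrightarrow2\|Y\|^4 .$$
Polarization finishes the proof. ∎

By the lemma and Bessel's inequality, for real $F\in L^2$ the quadratic form
$$Y\mapsto\mathbb E\big[(F-\mathbb EF)(\operatorname{Re}Y)^2\big]\quad\text{has Hilbert–Schmidt norm}\ll\|F\|_2\tag{2.1}$$
on the real Hilbert space $\mathcal H$. Sections 4–7 prove the following.

**Theorem 2.2.** *If $S$ is admissible and $\Omega$ is ergodic, then $\mathcal H$ is a complex Gaussian space.*

### 2.2. Deduction of Theorem 1.3

Let $Z$ be as in Theorem 1.3, and let $Z(f)$ be its image under a bounded spectral multiplier $f$. Finitely many admissible sets cover $\mathbb P$, so Theorem 2.2 gives $\|Z(f)\|_p\ll\sqrt p\,\|f\|_{L^2(\sigma)}$. It therefore suffices to show that, for $k\ge3$, the joint cumulant of $Z_1,\dots,Z_k$ vanishes, where $Z_i$ is $Z(f_i)$ or its conjugate.

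Partition $\mathbb P$ into the Voronoi cells of a maximal $\delta$-separated set. Write $I\perp J$ if the closures of the cells $I,J$ contain orthogonal lines $u,w$. There are $O(\delta^{1-2d})$ such pairs. Let $Z_{i,I}$ be $Z_i$ with $f_i$ replaced by $f_i1_I$. We claim that
$$\Big\|\sum_{I\perp J}Z_{1,I}Z_{2,J}\Big\|_2\to0\qquad(\delta\to0).\tag{2.2}$$

Each term has norm $O(\delta^d)$. Suppose exactly one factor is conjugated. Since $\xi_u-\xi_w$ determines $(u,w)$ in a Lipschitz way, each term is orthogonal to all but $O(1)$ others, and (2.2) follows.

Otherwise, $\xi_u+\xi_w$ determines the plane of $u$ and $w$. So each term is orthogonal to all but $O(1/\delta)$ terms $(u',w')$, of which $O(\eta/\delta)$ have $u'$ or $w'$ within $\eta$ of $u$. It remains to show that $\mathbb E\,Y_0Y_1Y_2Y_3\to0$ when the $Y_i$ are pieces multiplied by $\delta^{-d/2}$, located at lines $u_i$, with $u_0$ at distance at least $\eta$ from the others.

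For $i=1,2,3$ choose unit vectors $a\perp u_0,u_i$ and $b\perp u_i$ with $|b\cdot u_0|\gg\eta$, which is possible as $n\ge3$. Put $X_i=a^Tb+b^Ta$. On the cell of $u_i$ we have $\xi_u(X_i)=O(\delta^2)$. So translation by $s_iX_i$ with $|s_i|\le\delta^{-3/2}$ changes $Y_i$ by $o(1)$ in every $L^p$.

Average over $(s_1,s_2,s_3)$ and apply Cauchy–Schwarz three times to remove $Y_1,Y_2,Y_3$. What remains is the averaged expectation of a product of eight translates of the Gaussian $Y_0$ and its conjugate. The image of the spectral measure of $Y_0$ under $\xi\mapsto\xi(X_i)$ has density $O_\eta(1/\delta)$. By Plancherel, each covariance between two of the eight translates has mean square $O_\eta(\delta^{1/2})$. Wick's formula now proves (2.2).

Consider the assertion that the cumulant vanishes whenever, for each $\{i,j\}$ in a set $\mathcal E$ of pairs, no line of $\operatorname{supp}f_i$ is orthogonal to a line of $\operatorname{supp}f_j$. If $\mathcal E$ contains all pairs, this follows from Theorem 2.2 after subdividing the supports.

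We can remove a pair, say $\{1,2\}$, from $\mathcal E$. Indeed, as a function of $(Z_1,Z_2)$ the cumulant is a sum of terms $\mathbb E[FZ_1Z_2]$ and $\mathbb E[FZ_1]\,\mathbb E[F'Z_2]$ with $F,F'\in L^2$. The pairs $I\perp J$ contribute $o(1)$, by (2.2) and because orthogonal pairs are $\sigma\times\sigma$-null. The other pairs contribute zero. Removing all pairs in turn proves Theorem 1.3. ∎

## 3. Fourier Expansion and Local Limits of Degenerate Eisenstein Series

Put $\tau=nt$, $s=\frac12+it$ and $w=ns$. We use coordinates $z=(x,h)$ on $SL_n(\mathbb R)/SO(n)$, with $x\in\mathbb R^d$ and $h$ positive definite of size $d$:
$$g(z)=(\det h)^{-1/n}\begin{pmatrix}1&xh\\0&h\end{pmatrix}.$$
A *reference law* takes $x$ uniform on $\mathbb R^d/\mathbb Z^d$ and, independently, $h$ with a smooth compactly supported density. The goal of this section is the following proposition.

**Proposition 3.1.** *Let $g=g(z)$, where $z$ has a reference law. Then $Z_t$ is tight and $|Z_t(0)|^2$ is uniformly integrable. Every limit is stationary, and almost all its ergodic components have covariance $\hat\sigma(X)=\int e^{i\xi_u(X)}d\sigma$.*

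### 3.1. Fourier Expansion

Let $H(y)=(1+|y|^2)^{-w/2}$ on $\mathbb R^d$, $e(x)=e^{2\pi ix}$, and $b_q=\sum_{l\mid q}l^{d-w}$. Write $v=(q,a)$ and apply Poisson summation in $a$, as in [Zha, §3]:
$$\zeta(w)E(g(z),s)=E_0+(\det h)^{s-1}\sum_{0\ne m\in\mathbb Z^d}b_{\gcd m}\hat H(mh^{-1})e(m\cdot x),$$
$$E_0=\tfrac12(\det h)^s\sum_{a\ne0}|ah|^{-w}+(\det h)^{s-1}\zeta(w)\frac{\Lambda(w-d)}{\Lambda(w)} .$$
The sum in $E_0$ is defined by analytic continuation. Expanding $|b_q|^2=q^{d-1}|\sum_{l\mid q}l^{w-d}|^2$ gives, uniformly in $\tau$ because $n\ge3$,
$$\sum_{q\le Q}|b_q|^2q^{-d}=\frac{\zeta(d)|\zeta(w)|^2}{\zeta(n)}\log Q+O(1).\tag{3.1}$$
Note that $|\zeta(w)|\asymp1$. The vector $mh^{-1}$ has length $\asymp|m|$ and density $O(|m|^{-d})$. So for $F\in L^2(\mathbb R^d)$ and any set $\mathcal Q$, Parseval gives
$$\mathbb E\Big|\sum_{\gcd m\in\mathcal Q}b_{\gcd m}\hat F(mh^{-1})e(m\cdot x)\Big|^2\ll\int|\hat F(\eta)|^2\sum_{q\in\mathcal Q,\ q\ll|\eta|}\frac{|b_q|^2}{q^d}\,d\eta .\tag{3.2}$$

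The term $E_0$ is bounded in $L^2$. To see this, repeat the expansion with $d'=d-1,\dots,1$ in place of $d$. The coefficients $\sum_{l\mid m}l^{d'-w}$ have bounded mean square on $\mathbb Z^{d'}$. The ratios $\Lambda(w-d')/\Lambda(w)$ for $0\le d'\le d$ are bounded, by Stirling's formula and the convexity bound.

Identify $y$ with the line through $(1,y)$, so that $|H|^2dy=\pi^{n/2}\Gamma(n/2)^{-1}d\sigma$. Given $\varepsilon>0$, choose finitely many smooth functions $0\le f\le1$ with $\|1-\sum f\|^2_{L^2(\sigma)}\le\varepsilon$. Take them supported in disjoint small balls that avoid $y=0$ and $|y|=1$.

We replace $H$ by $\sum Hf$ and restrict to $\tau^\varepsilon\le\gcd m\le\tau^{1-\varepsilon}$. Since $\|\nabla H\|_2\ll\tau$, (3.1) and (3.2) show that this changes $Z_t(X)$ by $O(\varepsilon)+o(1)$ in mean square.

The phase $\log(1+|y|^2)$ has nondegenerate Hessian off $|y|=1$. By stationary phase, the piece attached to $f$ is, up to $o(1)$ in $L^2$,
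$$E_f(z)=\sum_m\beta(m)\,a(m/\tau,h)\,e^{i\tau\Phi(m/\tau,z)},\qquad\beta(m)=\Big(\frac{\Lambda(n)}{\log t}\Big)^{1/2}\frac{b_{\gcd m}}{\zeta(w)\tau^{d/2}} .$$
Here $a$ is smooth and forces $|m|\asymp\tau$. The phase $\Phi(\mu,z)$ is the critical value of $b\mapsto-\log|(1,b)g(z)|-2\pi\mu\cdot b$.

Let $u(\mu,z)$ be the direction of $(1,b)g(z)$ at the critical point. The map $\mu\mapsto u$ is a diffeomorphism near the support of $a$, and it carries $|a|^2d\mu$ to $|Hf|^2dy$. The derivative of $\Phi$ along $g(z)e^{-X}$ is $\xi_u(X)$. Primitive vectors equidistribute with density $1/\zeta(d)$, so (3.1) gives, uniformly in $z$,
$$\sum_m|\beta(m)a(m/\tau,h)|^2\,\delta_{u(m/\tau,z)}\longrightarrow\sigma_f:=(1-2\varepsilon)f^2\sigma .\tag{3.3}$$

### 3.2. Off-Diagonal Contribution

**Lemma 3.2.** *Let $\eta=\varepsilon/10d$. After deleting a set of frequencies on which $\sum|\beta(m)|^2=o(1)$, we have*
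$$\sum_{m}\ \sum_{0<|l||l'|\le\tau^{1+\eta}}|\beta(m)\beta(m+l)\beta(m+l')\beta(m+l+l')|=o(1).$$

*Proof.* Let $\mathcal M_Q$ be the set of frequencies with $Q\le\gcd m<2Q$, and put $M_Q=\tau^dQ^{1-d}$. Then $|\mathcal M_Q|\ll M_Q$, and $|\beta|^2\le\tau^{o(1)}/M_Q$ on $\mathcal M_Q$. For $1\le r\ll\tau$ we claim
$$\#\{(m,m')\in\mathcal M_Q\times\mathcal M_{Q'}:0<|m-m'|\le r\}\ll M_QN_{Q'}(r),\qquad N_Q(r)=\frac{rQ}\tau+r^dQ^{1-d}.$$

Parallel pairs give the first term. For the others, write $m=qk$ and $m'=q'k'$ with $q,q'$ the gcds, and fix $q,q'$. The $d$ points $(k_i,k_i')$ lie in a symmetric parallelogram of area $O(\tau r/QQ')$. Two of them are linearly independent, so the parallelogram contains $O(\tau r/QQ')$ lattice points. The total $QQ'(\tau r/QQ')^d$ is the second term.

Delete every $m$ that has more than $\tau^\eta N_{Q'}(r)$ other points of $\mathcal M_{Q'}$ within distance $r$, for some dyadic $r,Q'$. This removes mass $\tau^{-\eta+o(1)}$.

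Now consider parallelograms with vertices in $\mathcal M_{Q_1},\dots,\mathcal M_{Q_4}$ and sides of size $r,r'\ge1$, where $rr'\ll\tau^{1+\eta}$. Count them from each vertex in turn and take the geometric mean. Their number is
$$\ll\tau^{2\eta}\prod_i\big(M_{Q_i}N_{Q_i}(r)N_{Q_i}(r')\big)^{1/4}.$$
For $\tau^\varepsilon\ll Q\ll\tau^{1-\varepsilon}$ and $d\ge2$, multiplying out gives $N_Q(r)N_Q(r')\ll\tau^{d\eta-\varepsilon}M_Q$. The lemma follows. ∎

*Proof of Proposition 3.1.* Make the deletion, and let $E_f(X)$ be the value of $E_f$ at $g(z)e^{-X/\tau}$. This is the same sum with amplitude $ae^{i\xi_u(X)}+O(1/\tau)$, which does not depend on $x$.

In $\mathbb E|E_f(X)|^2|E_f(X')|^2$, the $x$-integral forces the four frequencies to form a parallelogram, with sides $l,l'$ say. The second fundamental form of $\mathbb P$ on tangent directions $a,a'$ has norm $\gg|a||a'|$. As the support of $f$ is small, the phase has $z$-gradient $\gg|l||l'|/\tau$, while all its derivatives are $O(|l||l'|/\tau)$. Integration by parts removes the terms with $|l||l'|>\tau^{1+\eta}$; compare Ki [Ki] for $GL(2)$. By Lemma 3.2 and (3.3),
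$$\mathbb E\,E_f(X)\overline{E_f(X')}\to\hat\sigma_f(X-X'),\qquad\mathbb E|E_f(X)|^2|E_f(X')|^2\to\hat\sigma_f(0)^2+|\hat\sigma_f(X-X')|^2 .$$

This gives the uniform integrability. Tightness follows from Parseval for $E_f$, and from elliptic regularity for $Z_t$. Limits are stationary because a fixed translation of $X$ amounts, up to $o(1)$, to a diffeomorphism in $z$ that tends to the identity.

Pass to a joint limit of $Z_t$ and the $E_f$. Since $\hat\sigma_f\to0$ at infinity in $V_0$, Fatou's lemma shows that the ergodic averages of $|E_f|^2$ equal $\hat\sigma_f(0)$. So in almost every ergodic component, $E_f$ has spectrum in $\operatorname{supp}f$ and mass $\hat\sigma_f(0)$. Now let $\varepsilon$ and the diameters of the supports tend to zero. ∎

### 3.3. Proof of Theorem 1.1

Let $Z$ be a limit as in Proposition 3.1. Extend it to $V$ by $X+aI\mapsto e^{i(a+\theta)}Z(X)$, where $\theta$ is an independent uniform phase. By Theorem 1.3, almost every $V$-ergodic component has the stated Gaussian law. That law is already $V_0$-ergodic, because its spectral measure has no atoms. It is also an average of phase rotations of the law of $Z$, so $Z$ has that law.

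For a general law of $g$, approximate by a bounded, compactly supported density. Write $g=g(z)k$ and condition on $k\in SO(n)$. Conjugation by $k$ preserves the Gaussian law, so we may take $k=1$. The law of $z$ is dominated by a multiple of a reference law. Every limit is therefore stationary and dominated by a multiple of the Gaussian law, and equals it by ergodicity.

Corollary 1.2 follows from Theorem 1.1 and uniform integrability. ∎

## 4. An Extremal Field and Its Symmetries

From now on, suppose that Theorem 2.2 fails for an admissible set $S$.

### 4.1. The Extremal Field

For a suitable sign and suitable $\eta,M_0>0$, the functional
$$\Psi(Y)-\eta\|Y\|^2,\qquad\Psi(Y)=\pm\big(e^{\|Y\|^2/4}\,\mathbb E\cos\operatorname{Re}Y-1\big),$$
has positive supremum over all ergodic fields with $\sigma_Y\le M_0\sigma|_S$.

This supremum is attained. A maximizing sequence is band-limited and bounded in $L^4$, so a subsequence converges in law together with its covariances. By Lemma 2.1, the variance of $\mathcal A_r((Y\circ X)\overline Y)$ tends to zero as $r\to\infty$, uniformly along the sequence. So almost all ergodic components of the limit have the same spectral measure, and one of them is a maximizer. Call it $Z$. Then $Z\ne0$.

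In any ergodic system, the constraint defines a convex subset of $\mathcal H$. Adding the first order conditions at two copies $Z',Z''$ of $Z$ gives, with real inner products,
$$2\eta\|Z'-Z''\|^2\le\langle\nabla\Psi(Z')-\nabla\Psi(Z''),Z'-Z''\rangle .\tag{4.1}$$

Since $\mathbb E(\operatorname{Re}Y')^2=\|Y'\|^2/2$ on $\mathcal H$, the Hessian $K_Y$ of $\Psi$ is a multiple of the form (2.1) with $F=\cos\operatorname{Re}Y$, plus a form of rank at most two. Hence on bounded sets $K_Y$ has bounded Hilbert–Schmidt norm and is Lipschitz in $Y$, uniformly in the system.

The Hilbert–Schmidt norm of $K_Z$ can only increase under extension of the system. Taking an ergodic joining over $Z$ of a maximizing sequence of systems, we obtain one in which it is largest. In every further ergodic extension, $K_Z$ is extended by zero.

In this system choose $\lambda\in(0,\eta)$ that is not an eigenvalue of $K_Z$. Let $Y_1,\dots,Y_D$ be an orthonormal basis of the spectral subspace above $\lambda$, and put
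$$\mathbf Z=(Z,Y_1,\dots,Y_D).$$
**From now on $\Omega$ is the system generated by $\mathbf Z$.** In any ergodic system containing $\mathbf Z$, the spectral projection $\Pi$ of $K_Z$ above $\lambda$ is the projection onto the span of the $Y_i$, with a fixed spectral gap. This is seen by joining with the maximal system over $\Omega$.

### 4.2. The Centralizer

Let $C$ be the group of automorphisms of $(\Omega,m)$ that commute with $V$. The function $|c|=\|\mathbf Z\circ c-\mathbf Z\|$ is symmetric and subadditive, and it defines the weak topology of $C$.

**Lemma 4.1.** *There is $\delta_0>0$ with the following properties.*

1. *An ergodic self-joining of $\Omega$ with $\|\mathbf Z'-\mathbf Z\|\le\delta_0$ is the graph of an element of $C$.*
2. *If $|c^j|\le\delta_0$ for all $j$, then $c=1$.*
3. *$C$ is a Lie group, and $|\exp X|\asymp|X|$ for small $X$ in its Lie algebra $\mathfrak c$.*

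*Proof.* Let $\mathbf Z',\mathbf Z''$ be copies within $\delta_0$ of $\mathbf Z$ in an ergodic system, and put $\Delta=Z'-Z''$. By (4.1),
$$2\eta\|\Delta\|^2\le(\eta+O(\delta_0))\|\Delta\|^2+O(\|\Pi\Delta\|^2).$$
So $\|\Delta\|\ll\|\Pi\Delta\|$. The spectral gap gives $\|\Pi'-\Pi''\|\ll\|\Delta\|$ and $\|\Pi'-\Pi\|\ll\delta_0$. From the identity $Y_i'-Y_i''=\Pi'(Y_i'-Y_i'')+(\Pi'-\Pi'')Y_i''$ we deduce
$$\|\mathbf Z'-\mathbf Z''\|\ll\|\Pi(\mathbf Z'-\mathbf Z'')\|.\tag{4.2}$$

For (1), take two copies of the joining that are conditionally independent over $\mathbf Z$. In almost every ergodic component, $(\mathbf Z,\mathbf Z')$ and $(\mathbf Z,\mathbf Z'')$ have the same law, so the right side of (4.2) vanishes. Thus $\mathbf Z'$ is measurable over the first coordinate, and the same holds with the coordinates exchanged.

For (2), let $\Delta=\mathbf Z\circ c-\mathbf Z$, and suppose $|c^i|\le\delta_0$ for $i\le j$. Then $\Pi(\Delta\circ c^i)=\Pi\Delta+O(\delta_0\|\Delta\|)$. Summing over $i<j$ and using (4.2) gives $|c^j|\gg j|c|$.

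By (4.2) and (1), the set $\{|c|\le\delta_0\}$ is compact. A locally compact group without small subgroups is a Lie group (Gleason–Yamabe, see [MZ]). Finally, apply $j|c|\ll|c^j|\le j|c|$ to $c=\exp X$, with $j|X|$ a small constant. ∎

We choose a compact metric model of $\Omega$ on which $C$ acts continuously [Zi, B.10 and 2.1.19]. The group $C$ acts faithfully on $\mathcal H$, and $V$ is a central subalgebra of $\mathfrak c$.

For an abelian subalgebra $W\supset V$, write $\mathfrak z=\mathfrak z(W)$ for its centralizer and $C_W$ for the corresponding connected group. We abbreviate $(\exp P)\omega$ to $P\omega$.

**Lemma 4.2.** *Suppose all elements of $W$ are ad-nilpotent. Then a $W$-ergodic self-joining with $\|\mathbf Z'-\mathbf Z\|$ sufficiently small is the graph of $\exp X$ for some small $X\in\mathfrak z$.*

*Proof.* Nearly all $V$-ergodic components are graphs of elements $c$ with $|c|\le\delta_0/4$, and $W$ acts on these by conjugation. By the ergodic theorem, a positive proportion of them satisfy $|e^{sP}ce^{-sP}|\le\delta_0/4$ for a set of $s$ of density greater than $\frac12$, for each $P$ in a basis of $W$.

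For such $c$, the polynomial $s\mapsto\operatorname{Ad}(e^{sP}ce^{-sP})$ is bounded on an unbounded set, hence constant. So $P'=P-\operatorname{Ad}(c)P$ is central, and $e^{sP}ce^{-sP}=e^{sP'}c$. Every real number is a difference of two of the above $s$, so $|e^{sP'}|\le\delta_0$ for all $s$. By Lemma 4.1(2), $P'=0$.

These components are thus fixed by $W$. By ergodicity the joining is one of them. ∎

## 5. Choice of the Acting Group

### 5.1. Tangent Maps

Let $W\supset V$ be an abelian subalgebra of $\mathfrak c$. Decompose $\mathcal H=\int_{W^*}\mathcal H_\xi\,d\sigma_W(\xi)$ under $W$. The group $C_W$ acts on the fibers. Let $\mathfrak k_\xi\subset\mathfrak z$ be the ideal acting trivially on $\mathcal H_\xi$. By faithfulness, every conull set contains finitely many $\xi$ with $\bigcap\mathfrak k_\xi=0$.

By induction on dimension, $\sigma_W$ is a countable sum of mutually singular pieces $\sigma_j$. Each $\sigma_j$ is carried by an irreducible real algebraic set $\Sigma_j$ and vanishes on its proper algebraic subsets. We call the $\Sigma_j$ the *components* of $W$. Since $\mathbb P$ is algebraic, each of them projects into $\mathbb P\subset V^*$.

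For $\sigma_j$-almost every $\xi$, define the conormal space
$$N_\xi=\{dq(\xi):q\text{ a polynomial vanishing on }\Sigma_j\}\subset W .$$
For any polynomial $q$, we have $dq(\xi)\in N_\xi$ almost everywhere on $\{q=0\}$.

A linear map $L:W\to\mathfrak z$ is *tangent* if $L(N_\xi)\subset\mathfrak k_\xi$ almost everywhere. A bilinear map is *bitangent* if it is tangent in each variable. Both classes are stable under composition with $\operatorname{ad}\mathfrak z$.

Let $(x_i)$ be a basis of $W$, and let $L$ take values in an abelian algebra $A\supset W$. Then $L$ is tangent if and only if, for every component $\Sigma$ of $A$ and every polynomial $q$ on $W^*$,
$$q|_\Sigma=0\ \Longrightarrow\ \Big(\sum_i\partial_iq\cdot Lx_i\Big)\Big|_\Sigma=0.\tag{5.1}$$

In particular, the tangent maps $W\to W$ form the Lie algebra $\mathfrak g_W$ of the real algebraic group $G_W\subset GL(W)$ that preserves every component. Let $W_b$ be the span of $G_WV$. The supremum over $\bigcup\Sigma_j$ is a finite $G_W$-invariant norm on $W_b$. Hence
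$$G_W\text{ preserves an inner product on }W_b\supset V.\tag{5.2}$$
This is where the compactness of $\mathbb P$ enters.

The purpose of this section is to prove the following.

**Proposition 5.1.** *There is an abelian subalgebra $W\supset V$ such that:*

- **(a)** *all elements of $W$ are ad-nilpotent;*
- **(b)** *for each nonzero $\zeta\in W^*$, we have $\zeta(N_\xi)\ne0$ almost everywhere;*
- **(c)** *there is no nonzero bitangent map;*
- **(d)** *every tangent map takes values in $W$.*

### 5.2. Two Lemmata

**Lemma 5.2.** *Assume (a) and (b). Then the ideal $\mathfrak i\subset\mathfrak z$ spanned by the values of tangent maps acts nilpotently on $\mathfrak c$.*

*Proof.* Let $M$ be a composition factor of the $\mathfrak z$-module $\mathfrak z$. By faithfulness, $M$ occurs in $\mathfrak z/\mathfrak k_\xi$ for a non-null set of $\xi$, and for these $\xi$ the ideal $\mathfrak k_\xi$ kills $M$. So for tangent $L$, the map $x\mapsto\operatorname{ad}(Lx)|_M$ kills $N_\xi$ on a non-null set. By (b) it is zero. Hence $\mathfrak i$ acts nilpotently on $\mathfrak z$.

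By (a), the spaces $\{Y:(\operatorname{ad}W)^{j+1}Y=0\}$ filter $\mathfrak c$. Their successive quotients embed equivariantly in $\operatorname{Hom}(W^{\otimes j},\mathfrak z)$, so $\mathfrak i$ acts nilpotently on $\mathfrak c$. ∎

**Lemma 5.3.** *Every abelian $A\supset V$ contains some $W\supset V$ that satisfies (b) and has no nonzero bitangent map with values in $A$.*

*Proof.* We use induction on $\dim A$. Suppose that $W=A$ fails. In each case below we find a proper subspace $A'\supset V$, take $W\subset A'$ by induction, and check that $W$ also works for $A$.

**Case 1: $A$ fails (b).** Then some component $\Sigma$ is invariant under translation by a line $\mathbb R\zeta$. Since $\mathbb P$ is bounded, $A'=\ker\zeta$ contains $V$. Let $L:W\to A$ be tangent. Translating (5.1) by $\zeta$ shows that $\zeta\circ L$ kills $N_\xi$ on a non-null set. By (b) for $W$, the map $L$ takes values in $A'$.

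**Case 2: $\mathfrak g_A$ contains a nilpotent $\nu\ne0$.** By (5.2), $A'=\ker\nu$ contains $V$. If $B:W\times W\to A$ is bitangent, so is $\nu B$, as we see by applying the derivation $\nu$ to (5.1). If $B\ne0$, the last nonzero $\nu^jB$ takes values in $A'$, which is impossible.

**Case 3: neither of these.** A real algebraic Lie algebra without nonzero nilpotents is the sum of a compact algebra and a split central torus. So $A$ is an orthogonal sum of $\mathfrak g_A$-modules $M_i$, on each of which $\mathfrak g_A$ acts by scalars plus skew operators.

Let $B:A\times A\to A$ be a nonzero bitangent map. We may take it symmetric or skew. Since $B(M_i,M_j)\subset M_i\cap M_j$, we may also take it supported on one summand $M$. Write $B_P=B(P,\cdot)\in\mathfrak g_A$.

Suppose $B$ is symmetric. The usual computation of the first prolongation of the conformal algebra gives
$$B(P,Q)=\langle e,P\rangle Q+\langle e,Q\rangle P-\langle P,Q\rangle e$$
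on $M$, for some $e\ne0$. The $B_P$ then generate all dilations and rotations of $M$, and they kill the other summands. The resulting orbits in $M^*\setminus0$ are open. So a component on which $M$ does not vanish is invariant under translation by $M^*$. This contradicts (b) for $A$.

Hence $B$ is skew. As $B_PP=0$, each $B_P$ is a skew operator, and $\langle B(P,Q),Q'\rangle$ is alternating. Among such $B$, choose one for which the orthogonal complement $M$ of its kernel is smallest. The connected group $H$ generated by the $B_P$ is then irreducible on $M$, since otherwise $B$ would split as above.

We claim that $V\subset A':=M^\perp$. Let $\xi$ be a point of a component, lying over $u\in\mathbb P$. Take linear forms $\ell,\ell'$ on $\mathbb R^n$ with $\ell(u)=0$ and $\ell'(u)=1$. The elements $x=\ell^2$, $x'=\ell\ell'$ and $x''=\ell'^2$ of $V$ satisfy $xx''=x'^2$ on the component. Apply one or two of the derivations $B_y$ and evaluate at $\xi$:
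$$\xi(B_yx)=0,\qquad\xi(B_yB_{y'}x)=2\,\xi(B_yx')\,\xi(B_{y'}x').$$
Identify $\xi$ with a vector of $A$. The left side of the second identity is then $\langle B_xB_\xi y,y'\rangle$, so $B_xB_\xi$ is symmetric of rank at most one.

Two skew operators with symmetric product commute. Each is then an invertible skew operator on the range of the product, so that range has even dimension. Therefore $B_xB_\xi=0$ and $\xi(B_yx')=0$. The elements $x,x'$ and $I$ span $V$, and $B_yI=0$. As $\xi$ was arbitrary, $B_yV=0$, which is the claim.

Now let $L:W\to A$ be tangent. If $\xi|_M\ne0$, the differences $h\xi-\xi$ with $h\in H$ span $M^*$. By (5.1), the $M$-part of $L$ kills the conormal spaces of $W$ on a non-null set. By (b) for $W$, the map $L$ takes values in $A'$. ∎

### 5.3. Proof of Proposition 5.1

Let $\mathfrak u\subset\mathfrak c$ be a maximal subalgebra of ad-nilpotent elements. Its center $A$ contains $V$. Take $W\subset A$ from Lemma 5.3. Since $\mathfrak u$ normalizes $\mathfrak i$, Lemma 5.2 and maximality give $\mathfrak i\subset\mathfrak u$. If there were a nonzero bitangent map, Engel's theorem would give one killed by $\operatorname{ad}\mathfrak u$. Its values would lie in $A$, which is impossible. So (a), (b) and (c) hold.

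Among all $W$ satisfying (a), (b) and (c), take one of largest dimension, and let $L$ be tangent. The map $(x,y)\mapsto[Lx,Ly]$ is bitangent, hence zero. So $W'=W+LW$ is abelian, and it satisfies (a) by Lemma 5.2.

For almost every $\xi'\in W'^*$, with restriction $\xi$ to $W$, differentiating (5.1) gives
$$N_\xi\subset N_{\xi'},\qquad LN_\xi\subset N_{\xi'}+W .$$
Thus if $L'$ is tangent for $W'$, then $L'|_W$ is tangent for $W$. If moreover $L'|_W=0$, then $L'\circ L$ is tangent for $W$.

By (c), a bitangent map on $W'$ therefore vanishes on $W\times W$, then on $LW\times W$ and $W\times LW$, and then on $LW\times LW$. The same argument with a functional in place of $L'$ gives (b) for $W'$. By maximality $W'=W$, which is (d). ∎

Fix this $W$. Write $G=G_W$ and $\mathfrak g=\mathfrak g_W$. Extend the inner product (5.2) to $W$, and let $B_R$ denote the ball of radius $R$ about the origin.

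## 6. Separation of Nearby Orbits

### 6.1. Limits of Pairs of Orbits

Fix a countable dense subgroup $C'\subset C_W$, and a countable family of vectors $Y\in\mathcal H$ that includes all those used below.

Call $T\subset\Omega$ *typical* if certain ergodic averages converge uniformly on $T$. The averages are over dilates of any ellipsoid in $W$ or in $W_b$. The functions averaged are $\varphi$ and $|Y\circ c-\varphi|^4$, with $\varphi$ continuous and $c\in C'$. By the pointwise ergodic theorem, Egorov's theorem and separability, there are typical sets of measure arbitrarily close to $1$.

Approximating $\mathbf Z$ by continuous functions and using Lemma 4.1(3), we obtain $\kappa_0>0$ with the following property.

**(F)** Let $\gamma$ be a linear map of $W$ near the identity, and let $\gamma'$ be affine, with $\kappa=\sup_{B_R}|\gamma-\gamma'|\le2\kappa_0$. The root mean square of $\mathbf Z(\gamma(P)\omega)-\mathbf Z(\gamma'(P)\omega)$ over $B_R$ is $\asymp\kappa$, up to an error $o(1)$ as $R\to\infty$, uniformly for $\omega\in T$. The same holds in $W_b$.

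Now let $R_k\to\infty$ and $g_k\to1$ in $G$. Let $\omega_k\in T$ and $\omega_k'\in cT$ for a fixed $c\in C'$. Push Lebesgue measure forward by
$$p\mapsto\big(p,\ (R_kp)\,\omega_k,\ (g_kR_kp)\,\omega_k'\big)\in W\times\Omega\times\Omega .$$
A subsequence converges to $\int\delta_p\otimes J_p\,dp$, where each $J_p$ is a $W$-invariant self-joining. Call $(J_p)$ a *limit family*.

Write $J$ for a random ergodic component of $J_p$, and put $e=\|\mathbf Z-\mathbf Z'\|_J^2$. Integrals and measures below are over $(p,J)$.

**Lemma 6.1.** *Let $F,F'$ be functions of the form $Y(\omega)-Y'(\omega')$, built from $W$-smooth vectors with spectrum in a component $\Sigma$. For a polynomial $q$ vanishing on $\Sigma$, define the current*
$$\mathbf j=\sum_i\langle(\partial_iq)F,F'\rangle_J\,x_i,$$
*where polynomials act by spectral calculus. Take finitely many currents and finitely many bounded functions $\psi(p,J)$. Then on any ball there are divergence-free fields $\mathbf j_k(p)$, and functions $\psi_k(p)$ with the same bounds as $\psi$, such that $(p,\mathbf j_k,\psi_k)\to(p,\mathbf j,\psi)$ in law and with second moments.*

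*Proof.* Because $G$ preserves $\Sigma$, the functions $F$ and $F'$ solve $q(-i\partial)F=0$ exactly along $P\mapsto(P\omega_k,(g_kP)\omega_k')$. Write
$$q(\xi)-q(\xi')=\sum_i(\xi_i-\xi_i')\,q_i(\xi,\xi').$$
The sesquilinear differential expressions in $(F,F')$ with symbols $q_i$ form a divergence-free field, and $q_i(\xi,\xi)=\partial_iq(\xi)$.

Average this field over $P$-balls of radius $r$. Let $k\to\infty$, using typicality and $g_k\to1$. Then let $r\to\infty$, using the mean ergodic theorem for $J_p$. The limit is $\mathbf j$. Approximate each $\psi$ by continuous functions on $W\times\Omega^2$ and take a diagonal sequence. ∎

### 6.2. The Drift Is Affine

**Proposition 6.2.** *There is $\varepsilon_0>0$ with the following property. Suppose a limit family has $\varepsilon^2:=\int_{B_1}e\le\varepsilon_0^2$. Then there are $c\in C_W$ and $L\in\mathfrak g$, with $|c|+\|L\|\ll\varepsilon$, such that $J_p$ is the graph of $c\exp(Lp)$ for almost every $p\in W$.*

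*Proof.* Let $\delta>0$ be small. Call $(p,J)$ *bad* if $e>\delta^2$, and let $b$ be the measure of the bad set over $B_1$. Off the bad set, $J$ is the graph of $\exp X$ with $X\in\mathfrak z$ and $|X|^2\asymp e$, by Lemma 4.2. Put $X=0$ on the bad set.

**Step 1: a Korn inequality.** We show that for some $X_0\in\mathfrak z$ and $L\in\mathfrak g$,
$$\|X-X_0-Lp\|_{L^2(B_1)}\ll\delta\varepsilon+b^{1/2},\tag{6.1}$$
with a constant independent of $\delta$.

Take $F=Y(\omega')$ and $F'=Y'(\omega)$, where $Y,Y'$ are $C_W$-smooth vectors in the spectral subspace of one piece $\sigma_j$. The current is then
$$\mathbf j=\text{const}+\mathcal JX+O(|X|^2+1_{\rm bad}),$$
with $\mathcal J$ linear. For a linear map $L:W\to\mathfrak z$, the divergence of $p\mapsto\mathcal JLp$ is, up to sign,
$$\int\big\langle L(dq(\xi))\,Y_\xi,Y'_\xi\big\rangle\,d\sigma_j .$$
These numbers all vanish exactly when $L$ is tangent, which by (d) means $L\in\mathfrak g$. So finitely many of them form a linear map $\mathcal L$ on $\operatorname{Hom}(W,\mathfrak z)$ with kernel $\mathfrak g$.

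Lemma 6.1 gives functions $X_k$ with
$$\limsup\|\mathcal L(\nabla X_k)\|_{H^{-1}(B_1)}\ll\delta\varepsilon+b^{1/2}.$$
By (c), $\nabla^2X_k$ is a fixed linear function of $\nabla\mathcal L(\nabla X_k)$. It therefore obeys the same bound in $H^{-2}$.

Nečas's inequality states that on a ball, $\inf_a\|f-a\|_{H^l}\ll\|\nabla f\|_{H^{l-1}}$ for every integer $l$ (see [AG]). Two applications put $X_k$ within the required $L^2$ distance of an affine map. The image under $\mathcal L$ of its linear part obeys the same bound, so we may project that linear part to $\mathfrak g$. This proves (6.1).

**Step 2: transport of energy.** Let $\sigma_{\mathbf Z}$ be the spectral measure of $\mathbf Z$ on $W^*$. Write the spectral measure of $\mathbf Z-\mathbf Z'$ under $J_p$ as $e(p,\xi)\,d\sigma_{\mathbf Z}(\xi)$, where $0\le e(p,\xi)\le4$.

Apply Lemma 6.1 to $F=F'=\mathbf Z_I-\mathbf Z_I'$, where $I$ runs through a countable generating ring of bounded subsets of a carrier of each piece. We find that, for almost every $\xi$,
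$$e(p,\xi)\text{ is invariant under translation of }p\text{ by }N_\xi.\tag{6.2}$$
By (b) and compactness of the unit sphere,
$$\sup_{|\zeta|=1}\sigma_{\mathbf Z}\big\{\xi:\|\zeta|_{N_\xi}\|\le\alpha\big\}\to0\qquad(\alpha\to0).\tag{6.3}$$

Apply (6.3) to the normals of $\partial B_1$. We obtain finitely many open balls $U$ covering $\overline{B_1}$, and sets $\Xi_U\subset W^*$ with $\|\mathbf Z-\mathbf Z_{\Xi_U}\|\le\delta/4$. For each $\xi\in\Xi_U$, some vector of $N_\xi$ translates $U$ into $B_1$. By (6.2),
$$\int_U\|\mathbf Z_{\Xi_U}-\mathbf Z'_{\Xi_U}\|_J^2\le\varepsilon^2.\tag{6.4}$$

**Step 3: the bad set.** We show that $b\le\delta^2\varepsilon^2$ if $\varepsilon$ is small in terms of $\delta$. The argument is a form of velocity averaging [GLPS].

Fix $U$, a cutoff $0\le\chi\le1$ in $C_c^\infty(U)$, and $\kappa>0$. Choose $\alpha$ so that (6.3), taken at $2\alpha$, is at most $\kappa$. Let $\theta$ be much smaller than $\alpha$.

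Choose finitely many disjoint small sets $I\subset\Xi_U$, each near a regular point of one component, with $\|\mathbf Z-\sum\mathbf Z_I\|\le\delta/3$. We can arrange that on each $I$:

- $N_\xi$ is within $\theta$ of a fixed space $N_I$;
- each vector $\nu$ of an orthonormal basis of $N_I$ is within $\theta$ of $dq(\xi)$, for some $q$ vanishing on the component.

Put $m_I=\|\mathbf Z_I\|^2$ and $e_I=\|\mathbf Z_I-\mathbf Z_I'\|_J^2\le4m_I$. On the bad set, $\sum e_I>\delta^2/2$. The currents attached to these $q$ are $e_I(\nu+O(\theta))$. By (6.4),
$$\sum_I\int_Ue_I\le\varepsilon^2,\qquad\sum_I m_I^{-1}\|e_I\|_{L^2(U)}^2\le4\varepsilon^2,\qquad\sum_I\|e_I\|_{L^2(U)}\ll\varepsilon .$$

Let $f_I=\chi e_{I,k}$, with $e_{I,k}$ from Lemma 6.1. Split $\sum\hat f_I(\zeta)$ into three parts. The following bounds hold up to $o(1)$ as $k\to\infty$.

1. The part with $|\zeta|\le K$ has inverse transform uniformly $O_K(\varepsilon^2)$.
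2. Take the terms with $|\zeta|>K$ and $\|\zeta|_{N_I}\|\ge\alpha|\zeta|$. The divergence equations give $\partial_\nu f_I=\operatorname{div}O(\theta e_{I,k})+O_\chi(e_{I,k})$. So this part has $L^2$ norm $O_\chi((\theta+K^{-1})\varepsilon/\alpha)$.
3. For each $\zeta$, the remaining $I$ have $\sum m_I\le\kappa$. By Cauchy–Schwarz, this part has $L^2$ norm $O(\kappa^{1/2}\varepsilon)$.

Choose $\theta$ and $K^{-1}$ small, and then $\varepsilon$ small. By Chebyshev's inequality, the bad set over the interior of $\{\chi=1\}$ has measure $O(\kappa\varepsilon^2/\delta^4)$. Finitely many such sets cover $B_1$, and $\kappa$ was arbitrary. This proves the bound for $b$.

**Step 4: iteration.** Replace $g_k$ by $g_k\exp(-L/R_k)$. Replace $\omega_k'$ by $c_1^{-1}\omega_k'$, where $c_1\in C'$ is close to $\exp X_0$. The new limit family is $J_p$ composed with $(c_1\exp Lp)^{-1}$. By (6.1) and Step 3, its value of $\varepsilon$ is $O(\delta\varepsilon)$. Fix $\delta$ so that this is at most $\varepsilon/2$.

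Repeat. The corrections decrease geometrically, and $\exp W$ is central in $C_W$, so they converge to a single correction $c\exp(Lp)$. The corrected family is diagonal over $B_1$. It still satisfies (6.2), by continuity.

By (6.4), over each $U$ we now have $e\le\delta^2/4$, so $J$ is the graph of an element that fixes $\mathbf Z_{\Xi_U}$. All powers of this element have length at most $\delta/2$, so it is trivial by Lemma 4.1(2). Thus the family is diagonal over $B_\rho$ for a fixed $\rho>1$. Since (6.2) is scale invariant, it is diagonal over every $B_{\rho^j}$. ∎

## 7. Approximate Symmetries and the Proof of Theorem 2.2

### 7.1. Many Orbits Agree up to a Rotation

Let $d_R(\omega,\omega';g)$ be the root mean square of $\mathbf Z(P\omega)-\mathbf Z((gP)\omega')$ over $B_R$.

**Lemma 7.1.** *Let $T$ be typical of positive measure, and let $\varepsilon,\beta,\vartheta>0$. There are arbitrarily large $R$ and sets $T_R\subset T$ with $m(T_R)\ge R^{-\beta}$, such that any $\omega,\omega'\in T_R$ satisfy $d_R(\omega,\omega';g)\le\varepsilon$ for some $g\in G$ with $\|g-1\|\le\vartheta$.*

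*Proof.* We may take $\varepsilon$ small. Let $\varepsilon'$ be a small multiple of $\varepsilon$. Let $\mathcal C\subset C'$ be a finite $\varepsilon'/2$-net in a fixed compact neighborhood of $1$ in $C_W$. Choose $\Theta\ge2$ with $|\mathcal C|\le\Theta^{\beta/2}$.

Proposition 6.2 and compactness give the following. Suppose $R$ is large, $g$ is near $1$, and $\omega,\omega^*\in T$ satisfy $d_R(\omega,\omega^*;g)\le\varepsilon$. Then there are $c\in\mathcal C$ and $g'=g+O(1/R)$ in $G$ with $d_{2\Theta R}(\omega,c\omega^*;g')\le\varepsilon'$.

Put $R_j=\Theta^jR_0$ with $R_0$ large. We construct sets $T_j$ and maps $g_j:T_j\to G$ such that
$$d_{R_j}\big(\omega,\omega';g_j(\omega')^{-1}g_j(\omega)\big)\le\varepsilon\qquad(\omega,\omega'\in T_j).$$
Separability gives $T_0$ of positive measure, with $g_0=1$.

Given $T_j$, fix $\omega^*\in T_j$ and apply the statement above to each $\omega\in T_j$. Put $g_{j+1}(\omega)=g'$, and keep those $\omega$ that admit the most frequent $c$. The triangle inequality gives the condition for $j+1$.

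At each step the quotients $g_j(\omega')^{-1}g_j(\omega)$ change by $O(1/R_j)$, so they stay within $O(1/R_0)$ of $1$. Finally, $m(T_j)\ge|\mathcal C|^{-j}m(T_0)$. ∎

**Lemma 7.2.** *Fix a typical set $T^0$ of measure at least $0.99$. Let $\varepsilon,\beta,\vartheta>0$. For arbitrarily large $R$ there are a point $\omega'\in T^0$, a set $A$ with $m(A)\ge R^{-3\beta}$, and $g_\omega\in O(W_b)$ with $\|g_\omega-1\|\le2\vartheta$ for $\omega\in A$, such that $z(y):=\mathbf Z(y\omega')$ satisfies*
$$\operatorname*{Avg}_{y\in W_b,\ |y|\le r}|\mathbf Z(y\omega)-z(g_\omega y)|^2\ll\varepsilon^2\qquad(\omega\in A,\ 0<r\le R/2).\tag{7.1}$$

*Proof.* We may take $\varepsilon$ and $\vartheta$ small. Apply Lemma 7.1 to a typical set on which the averages of $1_{T^0}$ also converge uniformly. By (F), we may perturb $g$ by $\varepsilon/R$. So the triples $(\omega,\omega',g)$ with $\omega,\omega'\in T_R$, $\|g-1\|\le2\vartheta$ and $d_R\ll\varepsilon$ have measure $\gg R^{-2\beta-\dim G}$.

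For each such triple, apply the Hardy–Littlewood maximal inequality in $W$ and along the cosets of $W_b$. For at least half of all $P\in B_{R/2}$, the translated triple $(P\omega,(gP)\omega',g)$ has three properties:

- its second point lies in $T^0$;
- $d_r\ll\varepsilon$ for all $r\le R/2$;
- it satisfies the bound (7.1), with $g|_{W_b}$ in place of $g_\omega$.

Translation preserves the measure on triples. So the triples with these properties also have measure $\gg R^{-2\beta-\dim G}$.

For a given pair, two possible values $g,g'$ differ by at most $2\kappa_0/R$. Otherwise (F), at the large radius $r=\kappa_0/\|g-g'\|$, contradicts $d_r\ll\varepsilon$. Hence the pairs that occur have measure $\gg R^{-2\beta}$. Fix $\omega'$ by Fubini's theorem, and choose $g_\omega$ measurably. ∎

### 7.2. The Commutator Argument

We now work in $W_b$, of dimension $l$. Put
$$a=\frac1{2l^2},\qquad k=2l^2+2,\qquad r=R^{1/(k+1)}.$$
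We shall choose a large $M$ and a small $\beta$, then $\varepsilon$ and $\vartheta$, and finally $R$.

Suppose $\omega,x\omega\in A$. We call the Euclidean motion
$$\gamma(y)=g_\omega g_{x\omega}^{-1}y+g_\omega x$$
a *symmetry*. By (7.1), $z\circ\gamma-z$ has root mean square $O(\varepsilon)$ on $B_s$ for $|x|\le s\le R/4$. The same then holds for words of bounded length in symmetries with translation parts at most $s$, provided $s=o(R)$.

**Rotations of many sizes.** For $\omega\in\Omega$ and $x,x'\in B_r$ chosen at random, let $\pi(\theta)$ be the probability that
$$x\omega,\ x'\omega\in A\quad\text{and}\quad\|g_{x\omega}-g_{x'\omega}\|\le\theta .$$
Divide the space of matrices into cubes and apply Cauchy–Schwarz. This gives
$$\pi(2\theta)\ll\pi(\theta),\qquad\pi(r^{-a})\gg r^{-1/2}R^{-6\beta},$$
with constants depending only on $l$.

Now let $\theta=1/r$. By (7.1), (F) and typicality, the event forces the average of $Z((y+x)\omega)\overline{Z((y+x')\omega)}$ over $|y|\le\varepsilon r$ to have modulus at least $\|Z\|^2/2$. By Lemma 2.1, the second moment of this average is
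$$|\hat\sigma_Z(x-x')|^2+\operatorname*{Avg}_{y,y'}|\hat\sigma_Z(y-y')|^2 ,$$
where $\sigma_Z$ is now the spectral measure on $W_b^*$. Its projection to $V^*$ is at most $M_0\sigma$, so it gives mass $O(\rho^d)$ to balls of radius $\rho$. Hence $\pi(1/r)\ll_\varepsilon r^{-2}$.

Comparing these bounds, for small $\beta$ there are at least $c_1\log R$ dyadic $\theta\in[1/r,r^{-a}]$ with $\pi(\theta)>\pi(\theta/2)$. Here $c_1>0$ depends only on $l$. Each such $\theta$ yields a symmetry
$$\gamma(y)=gy+x,\qquad\theta/2<\|g-1\|\le\theta,\qquad|x|\le2r.\tag{7.2}$$

**Translations at most scales.** Let $I(s)=\int_{B_s}m(A\cap xA)\,dx$. Then $I(1)\ll1$, and $I(s)\gg s^lR^{-6\beta}$ by Cauchy–Schwarz. The integrand is nonnegative and positive definite, so its integral over any ball of radius $s$ is $O(I(s))$. Thus $I(s)\ll M^lI(s/M)$.

Call $s=M^j$ *thin* if, within $B_s$, the integrand vanishes outside some slab $|\langle x,e\rangle|\le s/M$ with $|e|=1$. For thin $s$ we have the better bound $I(s)\ll M^{l-1}I(s/M)$. Multiplying these inequalities shows that the proportion of thin scales up to $R$ is $O(\beta+1/\log M)$.

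To each dyadic $\theta$ attach the largest power $s$ of $M$ with $\theta^ks\le\kappa_0$. Each $s$ is attached to $O(\log M)$ values of $\theta$. So for large $M$ and small $\beta$, some $\theta$ as in (7.2) has a scale $s$ that is not thin. Fix these. We have $s\ll r^k=o(R)$. Since $a(k-1)>1$, we also have $|x|\le\theta s$.

Choose a unit vector $e$ in the top singular space of the normal operator $g-1$. As $s$ is not thin, for $\vartheta$ small there is a symmetry $\gamma_0(y)=g_0y+x_0$ with $|x_0|\le s$ and $|\langle x_0,e\rangle|\ge s/2M$. Therefore
$$\kappa_0M^{-2}\ll|(g-1)^kx_0|\le\kappa_0 .$$

**Commutators.** Define $\gamma_{j+1}=\gamma\gamma_j\gamma^{-1}\gamma_j^{-1}$, and write $\gamma_j(y)=g_jy+x_j$. Direct computation gives
$$\|g_{j+1}-1\|\le2\theta\|g_j-1\|,\qquad x_{j+1}=(g-1)x_j+O\big(\|g_j-1\|(\theta|x_j|+|x|)\big).$$
Since $\|g_0-1\|\ll\vartheta$ and $|x|\le\theta s$, induction gives
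$$\gamma_k(y)=y+(g-1)^kx_0+O(\vartheta)\qquad(y\in B_s).$$

Take $\vartheta$ much smaller than $\kappa_0M^{-2}$. By (F), the root mean square of $z\circ\gamma_k-z$ on $B_s$ is $\gg\kappa_0M^{-2}$. But $\gamma_k$ is a word of bounded length in symmetries, so this root mean square is $O(\varepsilon)$. For $\varepsilon$ small in terms of $M$, this is a contradiction.

This proves Theorem 2.2, and with it Theorems 1.3 and 1.1. ∎
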